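\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{co}{Corollary}
\newtheorem{re}{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\e{\varepsilon}
\newcommand{\pf}[1][]{\noindent{\bf Proof#1: \ }}
\def\endpf{\hfill\vrule height6pt width6pt depth0pt\medskip}

\title{Explicit Embeddings of $\ell_p^n$ and of Matrix Spaces into $\ell_1$ in Proportional Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $0<r<p<2$ we construct, in deterministic polynomial time, a $(1+\e)$-embedding of $\ell_p^n$ into $\ell_r^{Cn}$, where $C=C(p,r,\e)$, and an embedding of bounded distortion into $\ell_r^{(1+\eta)n}$. This removes the randomness from two theorems of Johnson and Schechtman. The second construction extends to Orlicz spaces, and to the matrix spaces built from them, when the concavity exponent is less than $2$.
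\end{abstract}

\section{Introduction}

A linear map $T$ between real (quasi-)normed spaces has distortion at most $K$ if $a\|x\|\le\|Tx\|\le Ka\|x\|$ for some $a>0$ and all $x$. A family of matrices or graphs is {\em explicit} if a deterministic algorithm produces its members in time polynomial in their size. In our embeddings the exponents and the error parameters are fixed, and real numbers such as $2^{-j/p}$ are regarded as given; $O(\log n)$ digits of each suffice.

For an increasing function $M$ with $M(0)=0$ and $M(1)=1$, the space $\ell_M^n$ is $\R^n$ with
\[
\|x\|_M=\inf\Big\{\tau>0:\ \sum_iM(|x_i|/\tau)\le1\Big\}.
\]
The values of $M^{-1}$ are also regarded as given. The space $\ell_{M_1}^n(\ell_{M_2}^m)$ consists of the $n\times m$ matrices, normed by taking the $M_2$-norm of each row and then the $M_1$-norm of the result.

Prochno and Sch\"utt \cite{ps}, and then Schechtman \cite{sc}, gave conditions under which such matrix spaces embed into $L_1$. The embedding in \cite{sc} is a tensor product of embeddings of the two factors. To place these spaces concretely in a small $\ell_1^N$ one therefore has to do so for the factors, and first of all for $\ell_p^n$, $1<p<2$. Johnson and Schechtman \cite{js1} proved that this space $(1+\e)$-embeds into $\ell_1^{C(p,\e)n}$. After a result of Naor and Zvavitch \cite{nz} with a logarithmic loss, they also proved that it embeds into $\ell_1^{(1+\eta)n}$ with distortion $C(p,\eta)$ \cite{js3}. For other exponents of the target space see \cite{js2,js3,fg}.

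All these embeddings are random, and the search for concrete ones is discussed in the survey \cite{js2}. Most of the work has gone into the case $p=2$. There Indyk \cite{in} reached $N=n^{1+o(1)}$, and Guruswami, Lee and Razborov \cite{glr} reached proportional dimension with slowly growing distortion; see also \cite{is}. For $1<p<2$, the best we know of comes from the theorem of Kane, Nelson and Woodruff \cite{knw} that bounded independence suffices for $p$-stable sums. It leads to $N$ polynomial in $n$. Karnin \cite{ka} and Guruswami, Manohar and Mosheiff \cite{gmm} found explicit subspaces of proportional dimension on which the normalized $\ell_p$ and $\ell_1$ norms are equivalent. That is a different problem, since such a subspace need not resemble $\ell_p^n$.

We allow multiple edges in graphs. In a bipartite graph, $\Gamma(S)$ is the set of neighbours of a set $S$ of left vertices. If the edges carry signs, the matrix of the graph has in position $(v,u)$ the sum of the signs of the edges from the left vertex $u$ to the right vertex $v$. We shall use three known facts.

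\medskip\noindent
(E) (Margulis, Gabber and Galil; see \cite[Section 8]{hlw}.) If $|V|$ is a perfect square and $t\ge1$, there is an explicit $8^t$-regular undirected graph on $V$ whose averaging operator has norm at most $2^{-t/6}$ on the functions of mean zero in $\ell_2(V)$. It is the $t$-th power of an $8$-regular graph for which this norm is at most $5\sqrt2/8$.

\medskip\noindent
(G) (Guruswami, Umans and Vadhan \cite[Theorem 3.5]{guv}, with $\alpha=1/70$.) For integers $2\le K\le u$ and $0<\e<1$ there is an explicit bipartite graph with $u$ left vertices, each of degree $D$, and at most $D^2K^{71/70}$ right vertices, such that $|\Gamma(S)|\ge(1-\e)D|S|$ whenever $|S|\le K$. Here $D$ is a power of $2$ and $D\le C(\e^{-1}\log^2u)^{71}$, with $C$ absolute.

\medskip\noindent
(W) (Weil's bound \cite[Theorem 5.38]{ln}.) If $R$ is a power of $2$ and $\alpha,\beta\in\F_R$ are not both zero, then $|\sum_{\xi\in\F_R}(-1)^{{\rm Tr}(\alpha\xi+\beta\xi^3)}|\le2\sqrt R$.

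\medskip
Theorem \ref{thm:main} gives explicit forms of both embeddings of Johnson and Schechtman, for all $0<r<p<2$. Combined with the argument of \cite{sc}, it places the matrix spaces of Corollary \ref{co:matrix} explicitly in $\ell_1^{(1+\eta)nm}$. It does not cover $p=2$.

\section{The main result}

\begin{thm}\label{thm:main}
{\rm(a)} Let $0<r<p<2$ and $\e>0$. For every $n$ there is an explicit embedding of $\ell_p^n$ into $\ell_r^N$ with $N\le C(p,r,\e)n$ and distortion at most $1+\e$.

\noindent
{\rm(b)} Let $0<r\le s<2$ and $0<\eta\le1$. Suppose that $M(1)=1$, that $M(t)/t^r$ is nondecreasing and that $M(t)/t^s$ is nonincreasing. For every $n$ there is an explicit embedding of $\ell_M^n$ into $\ell_r^N$ with $N\le(1+\eta)n$ and distortion at most $C(r,s,\eta)$. In particular this holds for $\ell_p^n$, $r<p<2$.
\end{thm}

A $p$-stable variable is a sum of jumps, about $2^j$ of which have size $2^{-j/p}$. Such series were used for random embeddings by Pisier \cite{pi}. We imitate them by sending each coordinate $x_i$, for each $j$, along $2^j$ signed edges with weight proportional to $2^{-j/p}$. All the edges must end in one set of $O(n)$ vertices. For a given $x$, the large jumps will arrive at distinct vertices because the graph expands almost without loss. The small jumps are far too numerous for this, and they will be controlled by an $\ell_q$ estimate with $p<q<2$. Lemma \ref{lm:all} provides a graph which has both properties for all $j$ at once.

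Several of the ideas have precedents. Lossless expanders were used as near isometries on sparse vectors in \cite{bgiks}. Lemma \ref{lm:lossless} is a result of the kind proved in \cite{crvw}. We prove the form we need by placing small graphs along a spectral expander, as in \cite{crvw,go}. Incoherent matrices are placed at the vertices of expanders, on a sequence of scales, in \cite{in,glr}. In (b) we append the identity to a matrix with few rows, as is done with random matrices in \cite{fg}.

\begin{lm}\label{lm:lossless}
Let $0<\gamma<1/4$, $k\ge k_0(\gamma)$ and $u\ge2^{216k}$. There is an explicit bipartite graph with $u$ left vertices and at most $2^{-2k}u$ right vertices, whose left degree $D\le2^{\gamma k}$ is a power of $2$, such that
\[
|\Gamma(S)|\ge(1-6\cdot2^{-\gamma k/100})D|S|\quad\text{whenever }|S|\le2^{-18k}u.
\]
\end{lm}

\pf
Put $\theta=2^{-6k}$, $\Delta=2^{108k}$ and $L=2^{\lfloor\gamma k/100\rfloor}$. Choose $V$ with $|V|$ a square and $u\le\Delta^2|V|\le4u$, and take the graph (E) on $V$ with $t=36k$. It has degree $\Delta$, and its averaging operator $P$ has norm at most $\theta$ on functions of mean zero. Label the edges at each vertex by the elements of $\F_\Delta$.

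The left vertices are the triples $(v,f,g)\in V\times\F_\Delta\times\F_\Delta$; all but $u$ of them are discarded at the end. Fix $L$ elements $a\in\F_\Delta$, and for each let $\pi_a(v,f,g)$ be the neighbour of $v$ along the edge labelled $f+ag$. Every fibre of $\pi_a$ has $\Delta^2$ points. On every fibre of every $\pi_a$ place a copy of the graph (G), with $K=\theta\Delta^2=2^{210k}$ and error $1/L$, giving each copy its own right vertices. If $D_1$ is the degree of these copies, then $D=LD_1\le Ck^{142}L^{72}\le2^{\gamma k}$ for large $k$. The number of right vertices is at most
\[
L|V|D_1^2\,2^{213k}\le4uD^22^{-3k}\le2^{-2k}u.
\]

Let $|S|\le\theta^3u$. Call a fibre heavy if it contains more than $K$ points of $S$, and let $X_a\subset V$ index the heavy fibres of $\pi_a$. Then $|X_a|\le|S|/(\theta\Delta^2)$. For $a\ne a'$ the map $(f,g)\mapsto(f+ag,f+a'g)$ is a bijection. So the number of triples lying in a heavy fibre of both $\pi_a$ and $\pi_{a'}$ is
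\[
\Delta^2\langle P1_{X_a},P1_{X_{a'}}\rangle
\le\Delta^2\Big(\frac{|X_a||X_{a'}|}{|V|}+\theta^2\sqrt{|X_a||X_{a'}|}\Big)\le2\theta|S|.
\]
If a point lies in $h$ heavy fibres, then $h\le1+\binom h2$. Summing over $S$, we see that there are at most $|S|+L^2\theta|S|\le2|S|$ incidences between points of $S$ and heavy fibres. The other fibres account for at least $(L-2)|S|$ incidences, and (G) applies to each of them. Hence
\[
|\Gamma(S)|\ge(1-1/L)D_1(L-2)|S|\ge(1-3/L)D|S|.
\]
\endpf

Next we introduce signs. The constant in (\ref{eq:Bnorm}) is close to $1$ although the estimate holds for all vectors. This will let us compose an unbounded number of these matrices.

\begin{lm}\label{lm:signed}
Let $1<q<2$. There are $c>0$ and $k_1\ge1$, depending only on $q$, with the following property. For $k\ge k_1$ and $u\ge2^{216k}$ there is an explicit signed bipartite graph with $u$ left vertices, each of degree $2^k$, and at most $2^{-ck}u$ right vertices, whose matrix $B$ satisfies
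\begin{equation}\label{eq:Bnorm}
\|By\|_q^q\le(1+2^{-ck})2^k\|y\|_q^q\quad\text{for all }y\in\R^u,
\end{equation}
and such that
\begin{equation}\label{eq:Bexp}
|\Gamma(S)|\ge(1-2^{-ck})2^k|S|\quad\text{whenever }|S|\le2^{-18k}u.
\end{equation}
\end{lm}

\pf
Take the graph of Lemma \ref{lm:lossless} with $\gamma=(1/q-1/2)/10<1/20$. Put $R=2^k/D\ge2^{(1-\gamma)k}$ and $\rho=\lceil2^{2\gamma k}\rceil$. Let $H$ be the $R\times\rho R$ matrix with entries $(-1)^{{\rm Tr}(\alpha\xi+\beta\xi^3)}$. Its rows are indexed by $\xi\in\F_R$ and its columns by $(\alpha,\beta)$, where $\alpha\in\F_R$ and $\beta$ runs over $\rho$ fixed elements of $\F_R$. Each $\beta$ contributes a Hadamard matrix, so $\|H\|_{2\to2}=\sqrt{\rho R}$. By (W), the inner product of two distinct columns is at most $2\sqrt R$ in absolute value.

Let $b=\lceil R^{1/4}\rceil$. Write $w\in\R^{\rho R}$ as $w'+w''$, where $w'$ keeps the $b$ coordinates of largest absolute value. Then $\|w'\|_2\le\|w\|_q$. Also $\|w''\|_\infty\le b^{-1/q}\|w\|_q$, whence $\|w''\|_2\le b^{1/2-1/q}\|w\|_q$. Therefore
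\begin{align*}
R^{-1/q}\|Hw\|_q\le R^{-1/2}\|Hw\|_2
&\le\big((1+2b/\sqrt R)^{1/2}+\sqrt\rho\,b^{-10\gamma}\big)\|w\|_q\\
&\le(1+4\cdot2^{-\gamma k})\|w\|_q .
\end{align*}

Divide the edges at each right vertex into as few groups of size at most $\rho R$ as possible. There are at most $2^{-2k}u+uD/(\rho R)$ groups. Give each group $R$ new right vertices, and assign distinct columns of $H$ to its edges. Replace each edge by $R$ edges from the same left vertex to the new vertices of its group, with signs read from its column. The new graph has left degree $DR=2^k$ and at most $(2^{-k}+2^{-\gamma k})u$ right vertices.

A set $S$ now has at least $R$ times as many neighbours as before. On the vertices of one group, $By$ equals $Hw$, where $w$ lists the values of $y$ at the left ends of the edges of that group, completed by zeros. Summing over the groups gives
\[
\|By\|_q^q\le(1+4\cdot2^{-\gamma k})^qRD\|y\|_q^q .
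\]
The lemma follows with $c=\gamma/200$.
\endpf

From now on $n\ge2$, $J=\lfloor2\log_2n\rfloor$ and $I=\{1,\dots,n\}\times\{0,\dots,J\}$. We let $\mu$ be the measure which gives mass $2^j$ to the point $(i,j)$.

\begin{lm}\label{lm:all}
Let $1<q<2$ and $0<\kappa<1$. There is an explicit signed bipartite graph with left vertex set $I$ and $m$ right vertices, $n\le m\le C(q,\kappa)n$, in which $(i,j)$ has degree $2^j$, whose matrix $A$ satisfies
\begin{equation}\label{eq:Anorm}
\|Ay\|_q^q\le2\int|y|^qd\mu\quad\text{for all }y\in\R^I,
\end{equation}
and such that
\begin{equation}\label{eq:Aexp}
|\Gamma(S)|\ge(1-\kappa)\mu(S)\quad\text{whenever }\mu(S)\le n/\kappa.
\end{equation}
\end{lm}

\pf
Put $k(j)=\lfloor j/432\rfloor$ and $\kappa_j=2^{-ck(j)}$. Choose $j_0=j_0(q,\kappa)$ so that
\[
k(j_0)\ge k_1,\qquad\sum_{j\ge j_0}\kappa_j\le\kappa/3,\qquad2^{j_0/2}\ge1/\kappa.
\]
For $0\le j\le J$ let $V_j$ consist of three blocks of $n$ vertices. The first block is $\{(i,j):1\le i\le n\}$, and we call the other two spare. Since $2^{216k(j)}\le2^{j/2}\le n$, Lemma \ref{lm:signed} gives, for $j_0\le j\le J$, a signed graph $B_j$ with left vertex set $V_j$, left degree $2^{k(j)}$ and at most $3n\kappa_j\le n$ right vertices. Identify these right vertices with vertices of a spare block of $V_{j-k(j)}$. The map $j\mapsto j-k(j)$ takes each value at most twice, so we can use a different block for each $j$. For $j<j_0$, join each vertex of $V_j$ by positive edges to $2^j$ terminal vertices of its own.

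The terminal vertices are our right vertices. There are between $3n$ and $3\cdot2^{j_0}n$ of them. The edges of our graph are the directed paths from $I$ to the terminal vertices, and the sign of a path is the product of the signs along it. By induction, exactly $2^j$ such paths start at each vertex of $V_j$. In particular there are at most $2n^3$ edges, and the graph is explicit.

One computes $Ay$ as follows. Start with the vectors $z_j\in\R^{V_j}$ which equal $y$ on the first block and vanish on the spare blocks. For $j=J,J-1,\dots,j_0$ in turn, write $B_jz_j$ into its assigned block, which is still empty, and set $z_j=0$. By (\ref{eq:Bnorm}), step $j$ multiplies $\sum_l2^l\|z_l\|_q^q$ by at most $1+\kappa_j$. This sum starts at $\int|y|^qd\mu$ and ends at $\|Ay\|_q^q$, which proves (\ref{eq:Anorm}).

Now run the same process with sets $S_j\subset V_j$, starting from $S$ and replacing $S_j$ at step $j$ by its set of neighbours in $B_j$. The sum $\sum_l2^l|S_l|$ starts at $\mu(S)$, never increases, and ends at $|\Gamma(S)|$. Thus, just before step $j$,
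\[
|S_j|\le2^{-j}n/\kappa\le2^{-j/2}n\le2^{-18k(j)}|V_j|.
\]
By (\ref{eq:Bexp}), this step multiplies the sum by at least $1-\kappa_j$. This proves (\ref{eq:Aexp}).
\endpf

Call an edge from a set $S$ {\em lonely} if no other edge from $S$ has the same right end. Suppose that $e$ edges leave $S$ and that $|\Gamma(S)|\ge(1-\kappa)e$. Then at most $2\kappa e$ of these edges are not lonely, because $d\le2(d-1)$ for a vertex which receives $d\ge2$ of them.

\medskip
\pf[ of Theorem \ref{thm:main}(a)]
Fix $q$ with $\max(1,p)<q<2$. Let $K\ge2$ be an integer, to be chosen depending only on $p,r,\e$. We may assume $n\ge K^6$, since for smaller $n$ we can restrict the embedding of $\ell_p^{K^6}$. Take the graph of Lemma \ref{lm:all} with $\kappa=K^{-6}$. Add isolated right vertices so that their total number $m$ is a square and $K^2n\le m\le C(q,K)n$. Put
\[
b=\lfloor m/(Kn)\rfloor,\qquad h=m/b.
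\]
Then $K\le b\le C(q,K)$ and $Kn\le h\le2Kn$. On the right vertices take a graph (E), of degree $\Delta$ bounded in terms of $q$ and $K$, whose averaging operator $P$ has norm at most $1/(Kb)$ on functions of mean zero.

For $x\in\R^n$ define
\[
y_{ij}=x_i(h/2^j)^{1/p}\quad(1\le i\le n,\ j\in\Z),\qquad z=A(y|_I).
\]
Let $v$ be a uniformly distributed right vertex and, given $v$, let $v_1,\dots,v_b$ be independent random neighbours of $v$ in the graph (E). Let $\zeta_1,\dots,\zeta_b$ be independent of these and of each other, and uniform on $\{\pm(1+a/K)^{-1/p}:a=0,\dots,K-1\}$. Put
\[
Tx=\sum_{l=1}^b\zeta_lz_{v_l}.
\]
This is a function on a space of $N=m(2K\Delta)^b$ equally likely points, and it depends linearly on $x$. So $T$ is an explicit $N\times n$ matrix, and $N/n$ is bounded in terms of $q$ and $K$. We shall show that, for $\|x\|_p=1$, the law of $Tx$ is close to a fixed $p$-stable law. Below, limits are taken as $K\to\infty$. They are uniform in $n\ge K^6$, in unit vectors $x$, and in $t$ in bounded subsets of $\R$.

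Summing geometric series over all $j\in\Z$, and then summing over $i$, gives for every $\tau>0$
\begin{equation}\label{eq:jumps}
\sum_{|y_{ij}|>\tau}2^j\le2h\tau^{-p},\qquad
\sum_{|y_{ij}|\le\tau}2^j|y_{ij}|^q\le C_1h\tau^{q-p},
\end{equation}
where $C_1=C_1(p,q)$. Let $z'$ and $z''$ be the images under $A$ of the parts of $y|_I$ on which $|y|>\tau$ and $|y|\le\tau$, respectively. By (\ref{eq:jumps}) and (\ref{eq:Anorm}),
\begin{equation}\label{eq:split}
|{\rm supp}\,z'|\le2h\tau^{-p},\qquad\|z''\|_q^q\le2C_1h\tau^{q-p}.
\end{equation}
Each $v_l$ is uniformly distributed. The $\zeta_l$ are symmetric and bounded by $1$, so $\E|\sum\zeta_la_l|^q\le\sum|a_l|^q$ for all scalars $a_l$. Since $b/m=1/h$, we obtain
\begin{equation}\label{eq:tail}
\Prob(|Tx|>\tau)\le\frac bm\big(|{\rm supp}\,z'|+\tau^{-q}\|z''\|_q^q\big)\le(2+2C_1)\tau^{-p}.
\end{equation}

Next we compare the functions
\[
\psi(t)=\frac1h\sum_v(1-\cos tz_v),\qquad
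\psi_0(t)=\frac1h\sum_{i=1}^n\sum_{j\in\Z}2^j(1-\cos ty_{ij}).
\]
We use the inequality $1-\cos a\le2\min(1,|a|^q)$ and the subadditivity of $a\mapsto\sqrt{1-\cos a}$. By (\ref{eq:jumps}) with $\tau=1/|t|$, we have $\psi_0(t)\le(4+2C_1)|t|^p$. Moreover $\sqrt{\psi_0}$ is even and subadditive. So the functions $\psi_0$ are uniformly bounded and equicontinuous on bounded sets.

Take $\tau=1/K$ in the splitting $z=z'+z''$, and define $\psi_1$ like $\psi$, with $z'$ in place of $z$. By (\ref{eq:split}),
\[
\big|\sqrt{\psi(t)}-\sqrt{\psi_1(t)}\big|^2\le\frac1h\sum_v(1-\cos tz_v'')\le4C_1|t|^qK^{p-q}.
\]
The set $S=\{(i,j)\in I:|y_{ij}|>1/K\}$ has $\mu(S)\le2hK^2\le n/\kappa$. By (\ref{eq:Aexp}), at most $4hK^{-4}$ edges from $S$ are not lonely. At the end $v$ of a lonely edge from $(i,j)$ we have $z'_v=\pm y_{ij}$. Hence $\psi_1$ differs by at most $8K^{-4}$ from the part of $\psi_0$ with $(i,j)\in S$.

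The terms of $\psi_0$ with $j<0$ add up to at most $2n/h\le2/K$. All the remaining terms have $|y_{ij}|\le1/K$; for $j>J$ this holds because $|y_{ij}|^p\le h/n^2\le K^{-2}$. By (\ref{eq:jumps}) they add up to at most $2C_1|t|^qK^{p-q}$. We conclude that $\psi-\psi_0\to0$.

Averaging over one dyadic period removes the dependence on $x$:
\[
\int_1^2\psi_0(t\sigma^{-1/p})\,d\sigma=\sum_i\int_0^\infty\big(1-\cos(tx_iw^{-1/p})\big)dw=c_p|t|^p,
\]
where $c_p=\int_0^\infty(1-\cos w^{-1/p})dw\in(0,\infty)$. The number $\E\psi_0(t\zeta_1)$ is a Riemann sum for the integral on the left, with mesh $1/K$. By equicontinuity it follows that $\E\psi(t\zeta_1)\to c_p|t|^p$.

Finally, let $g(v)=\E\cos(t\zeta_1z_v)$. Then $|g|\le1$, and the mean of $g$ is $\bar g=1-\E\psi(t\zeta_1)/b$. Conditioning on $v$ gives $\E e^{itTx}=\E(Pg(v))^b$, so
\[
|\E e^{itTx}-\bar g^{\,b}|\le b\,\E|Pg(v)-\bar g|\le1/K.
\]
Since $b\ge K$, we get $\E e^{itTx}\to e^{-c_p|t|^p}$. This is the characteristic function of a symmetric $p$-stable variable $Z$. By L\'evy's continuity theorem and (\ref{eq:tail}), we have $\E|Tx|^r\to\E|Z|^r\in(0,\infty)$ along any sequence of triples $(K,n,x)$ with $K\to\infty$. The convergence is therefore uniform in $n$ and $x$, and $T$ has distortion at most $1+\e$ for a suitable $K=K(p,r,\e)$.
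\endpf

\pf[ of Theorem \ref{thm:main}(b)]
Fix $q$ with $\max(1,s)<q<2$. Since $\|x\|_\infty\le\|x\|_M\le\|x\|_r$, we may assume that $n$ is larger than any given constant depending on $r,s,\eta$. The constants $C_2,C_3,c_1$ below depend only on $r,s,q$.

We first choose the sizes of the jumps. For $0\le j\le J$ put $t_j=M^{-1}(2^j/n)$ and $g_j=M(t_j)/t_j^r$. Then $t_{j+1}\ge2^{1/s}t_j$, and $g_j$ is nondecreasing. Select $j=0$ and, going upwards, select $j$ whenever $g_j$ is at least twice its value at the last selected index. With sums taken over the selected indices, we have for $a>0$
\begin{equation}\label{eq:weights}
\sum_{t_j<a}M(t_j)(a/t_j)^r\le2M(a),\qquad
\sum_{t_j\ge a}M(t_j)(a/t_j)^q\le C_2M(a).
\end{equation}
Indeed, the terms of the first sum are $g_ja^r\le M(a)$, and each is at least twice the preceding one. The terms of the second sum are at most $M(a)(a/t_j)^{q-s}$. For $0<a\le1$ we also have
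\begin{equation}\label{eq:weights2}
\frac1n(a/t_0)^r+\sum_{t_j<a}M(t_j)(a/t_j)^r\ge\frac14M(a).
\end{equation}
If $a\le t_0$, the first term is at least $M(a)$. Otherwise let $l$ be the largest index, selected or not, with $t_l<a$. Then $l<J$ and $M(a)\le2M(t_l)\le2g_la^r$, while the last selected $j\le l$ has $g_j\ge g_l/2$. This proves (\ref{eq:weights2}).

Define $y\in\R^I$ by $y_{ij}=x_i/t_j$ for selected $j$ and $y_{ij}=0$ otherwise. Let $\nu=\mu/n$, so that $(i,j)$ has mass $M(t_j)$. Assume $\|x\|_M=1$, which implies $\|x\|_\infty\le1$, and put
\[
\Phi(\tau)=\sum_iM(|x_i|/\tau),\qquad G(\tau)=\int\min(1,|y/\tau|^q)\,d\nu.
\]
Then $\Phi(1)=1$, and $a^{-s}\Phi(\tau)\le\Phi(a\tau)\le a^{-r}\Phi(\tau)$ for $a\ge1$. Write $d\tau^r$ for $r\tau^{r-1}d\tau$. For $a,\lambda>0$, direct integration gives
\[
\int_\lambda^\infty\min(1,(a/\tau)^q)\,d\tau^r\le\frac q{q-r}\,\lambda^r\min\big((a/\lambda)^r,(a/\lambda)^q\big).
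\]
So (\ref{eq:weights}), applied to the numbers $|x_i|/\lambda$, yields for all $\lambda>0$
\begin{equation}\label{eq:G}
\nu(|y|>\lambda)\le2\Phi(\lambda),\qquad\int_\lambda^\infty G(\tau)\,d\tau^r\le C_3\lambda^r\Phi(\lambda).
\end{equation}
Likewise (\ref{eq:weights2}), applied to the numbers $|x_i|/(2\lambda)$, yields for $\lambda\ge1$
\begin{equation}\label{eq:main}
\begin{aligned}
\int_\lambda^\infty\nu(|y|>\tau)\,d\tau^r&\ge(1-2^{-r})\int_{|y|>2\lambda}|y|^rd\nu\\
&\ge c_1\lambda^r\Phi(\lambda)-\frac1n\|x/t_0\|_r^r,
\end{aligned}
\end{equation}
where $c_1=(1-2^{-r})/16$.

We can now define the embedding. Choose $K\ge2$ with $16C_3K^{s-q}\le c_1/2$, and take $A$ and $m$ from Lemma \ref{lm:all} with $\kappa=K^{-q}$. Choose $k=k(r,s,\eta)\ge k_1$ so that $2^{-ck}\le\kappa$ and $2^{-ck}m\le\eta n$. For $n\ge2^{216k}$, take $B$ from Lemma \ref{lm:signed} with $u=m$, and put
\[
z=BAy,\qquad Tx=(x/t_0,\ 2^{-k/r}z).
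\]
The matrix $T$ has at most $(1+\eta)n$ rows. The product $BA$ is the matrix of the graph of paths through the two graphs, in which $(i,j)$ has degree $2^{k+j}$. It satisfies
\[
\|BAw\|_q^q\le4\cdot2^kn\int|w|^qd\nu\quad\text{for all }w\in\R^I,
\]
and $|\Gamma(S)|\ge(1-2\kappa)2^kn\,\nu(S)$ whenever $\nu(S)\le2^{-18k}$. Let
\[
F(\tau)=\frac1{2^kn}\,|\{v:|z_v|>\tau\}|,
\]
so that $F\le1$ and
\[
\frac1n\|Tx\|_r^r=\frac1n\|x/t_0\|_r^r+\int_0^\infty F(\tau)\,d\tau^r.
\]

For the upper estimate, split $y$ at the level $\tau$. We count the vertices reached by the large part and apply Chebyshev's inequality to the image of the small part. This gives $F(\tau)\le4G(\tau)$. Also $(a/t_0)^r\le1+nM(a)$ for all $a\ge0$. By (\ref{eq:G}) with $\lambda=1$,
\[
\frac1n\|Tx\|_r^r\le3+4C_3.
\]

For the lower estimate, put $\lambda=2^{(18k+1)/r}K$ and let $\tau\ge\lambda$. By (\ref{eq:G}), the set $S=\{|y|>\tau/K\}$ has $\nu(S)\le2(\lambda/K)^{-r}=2^{-18k}$. So at most $4\kappa2^kn\,\nu(S)$ edges from $S$ are not lonely. Let $z''$ be the image under $BA$ of the part of $y$ outside $S$. If $v$ is the end of a lonely edge from a point where $|y|>\tau$, then $|z_v|>\tau/2$ unless $|z''_v|>\tau/2$. Hence
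\begin{align*}
F(\tau/2)&\ge\nu(|y|>\tau)-4\kappa\,\nu(S)-4(2/\tau)^q\int_{I\setminus S}|y|^qd\nu\\
&\ge\nu(|y|>\tau)-16K^{-q}G(\tau/K).
\end{align*}
By (\ref{eq:G}) and a change of variable,
\[
\int_\lambda^\infty G(\tau/K)\,d\tau^r\le C_3\lambda^r\Phi(\lambda/K)\le C_3K^s\lambda^r\Phi(\lambda).
\]
Integrating the bound for $F(\tau/2)$ over $\tau\ge\lambda$ and using (\ref{eq:main}), we get
\[
\frac{2^r}n\|Tx\|_r^r\ge(c_1-16C_3K^{s-q})\lambda^r\Phi(\lambda)\ge\frac{c_1}2\lambda^{r-s}.
\]
The right side is positive and depends only on $r,s,\eta$.
\endpf

We return to matrix spaces.

\begin{co}\label{co:matrix}
{\rm(a)} If $1\le p_1\le\dots\le p_d<2$ and $\e>0$, then $\ell_{p_1}^{n_1}(\ell_{p_2}^{n_2}(\cdots\ell_{p_d}^{n_d}))$ embeds explicitly into $\ell_1^N$ with distortion at most $1+\e$ and $N\le Cn_1\cdots n_d$, where $C=C(p_1,\dots,p_d,\e)$.

\noindent
{\rm(b)} Let $1\le r<p\le s<2$ and $0<\eta\le1$. Let $M_1,M_2$ be Orlicz functions with $M_1(1)=M_2(1)=1$ such that $M_1(t)/t^r$ and $M_2(t)/t^s$ are nonincreasing and $M_2(t)/t^p$ is nondecreasing. Then $\ell_{M_1}^n(\ell_{M_2}^m)$ embeds explicitly into $\ell_1^N$ with $N\le(1+\eta)nm$ and distortion at most $C(r,p,s,\eta)$.
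\end{co}

\pf
For (a), embed the innermost space into $\ell_{p_{d-1}}^{Cn_d}$ by Theorem \ref{thm:main}(a), or by the identity if $p_{d-1}=p_d$. This reduces $d$ by one. Continue in the same way, with $p_0=1$.

For (b), we apply Theorem \ref{thm:main}(b) three times, with $\eta/7$ in place of $\eta$. Write $L_1,L_r$ for the spaces over the uniform probability measure on a finite set. Let $T_1$ embed $\ell_{M_1}^n$ into $L_1$. Let $T_2$ be an embedding of $\ell_{M_2}^m$ into $\ell_p^{m'}$, followed by an embedding of $\ell_p^{m'}$ into $L_1$. The last map is also bounded into $L_r$. Indeed, for $M(t)=t^p$ the numbers $M(t_j)/t_j^r$ increase geometrically. So (\ref{eq:weights}) holds for the exponent $r$, with another constant in place of $2$, and the proof of the upper estimate applies. Thus $\|T_2x\|_{L_1}$ and $\|T_2x\|_{L_r}$ are both equivalent to $\|x\|_{M_2}$.

The rest is the argument of \cite{sc}. If a matrix has rows $a_i$, the $L_1$ norm of its image under $T_1\otimes T_2$ is equivalent to
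\[
\int\big\|(|T_2a_i(\omega)|)_i\big\|_{M_1}d\omega .
\]
By the triangle inequality this is at least $\|(\|T_2a_i\|_{L_1})_i\|_{M_1}$. The space $\ell_{M_1}^n$ is $r$-concave with a constant depending only on $r$, so it is at most $C\|(\|T_2a_i\|_{L_r})_i\|_{M_1}$. Finally, $(1+\eta/7)^3\le1+\eta$.
\endpf

\begin{re}
The proof of Theorem \ref{thm:main}(a) controls the whole distribution. For $0<p<2$ and $\e>0$ it gives an explicit list of $C(p,\e)n$ vectors $w\in\R^n$ with the following property. For every unit vector $x\in\ell_p^n$, if $w$ is drawn uniformly from the list, then the distribution function of $\langle w,x\rangle$ is everywhere within $\e$ of that of $Z$. So $\log_2n+O(1)$ random bits suffice to simulate all $p$-stable sums of length $n$. For small $\e$ this is optimal, since any fewer than $n$ vectors are orthogonal to some unit vector $x$.
\end{re}

\begin{re}
We have not tried to optimize the dependence of the constants on $\e$ and $\eta$. It is much worse than in the random constructions.
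\end{re}

The proof needs an exponent $q$ strictly between $p$ and $2$. The inequality $q<2$ is used in Lemma \ref{lm:signed}, and $q>p$ is used to sum the small jumps in (\ref{eq:jumps}). The method therefore does not answer the well-known question at the endpoint:

\medskip\noindent
$\bullet$ {\em Is there an explicit embedding of $\ell_2^n$ into $\ell_1^{Cn}$ with distortion independent of $n$?}

\begin{thebibliography}{BGIKS}

\bibitem[BGIKS]{bgiks} R. Berinde, A. Gilbert, P. Indyk, H. Karloff and M. Strauss, Combining geometry and combinatorics: a unified approach to sparse signal recovery, Proc. 46th Allerton Conference (2008), 798--805.

\bibitem[CRVW]{crvw} M. Capalbo, O. Reingold, S. Vadhan and A. Wigderson, Randomness conductors and constant-degree lossless expanders, Proc. 34th STOC (2002), 659--668.

\bibitem[FG]{fg} O. Friedland and O. Gu\'edon, Sparsity and non-Euclidean embeddings, Israel J. Math. 197 (2013).

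\bibitem[Go]{go} L. Golowich, New explicit constant-degree lossless expanders, Proc. SODA (2024).

\bibitem[GLR]{glr} V. Guruswami, J. R. Lee and A. Razborov, Almost Euclidean subspaces of $\ell_1^N$ via expander codes, Combinatorica 30 (2010), 47--68.

\bibitem[GMM]{gmm} V. Guruswami, P. Manohar and J. Mosheiff, $\ell_p$-spread and restricted isometry properties of random sparse biregular matrices, Proc. 37th Computational Complexity Conference (2022).

\bibitem[GUV]{guv} V. Guruswami, C. Umans and S. Vadhan, Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes, J. ACM 56 (2009), Art. 20.

\bibitem[HLW]{hlw} S. Hoory, N. Linial and A. Wigderson, Expander graphs and their applications, Bull. Amer. Math. Soc. 43 (2006), 439--561.

\bibitem[In]{in} P. Indyk, Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$, Proc. 39th STOC (2007), 615--620.

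\bibitem[IS]{is} P. Indyk and S. Szarek, Almost-Euclidean subspaces of $\ell_1^N$ via tensor products: a simple approach to randomness reduction, arXiv:1001.0041.

\bibitem[JS1]{js1} W. B. Johnson and G. Schechtman, Embedding $\ell_p^m$ into $\ell_1^n$, Acta Math. 149 (1982), 71--85.

\bibitem[JS2]{js2} W. B. Johnson and G. Schechtman, Finite dimensional subspaces of $L_p$, Handbook of the Geometry of Banach Spaces, Vol. I, North-Holland, 2001, 837--870.

\bibitem[JS3]{js3} W. B. Johnson and G. Schechtman, Very tight embeddings of subspaces of $L_p$, $1\le p<2$, into $\ell_p^n$, Geom. Funct. Anal. 13 (2003), 845--851.

\bibitem[KNW]{knw} D. M. Kane, J. Nelson and D. P. Woodruff, On the exact space complexity of sketching and streaming small norms, Proc. SODA (2010), 1161--1178.

\bibitem[Ka]{ka} Z. S. Karnin, Deterministic construction of a high dimensional $\ell_p$ section in $\ell_1^n$ for any $p<2$, Proc. 43rd STOC (2011).

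\bibitem[LN]{ln} R. Lidl and H. Niederreiter, Finite Fields, 2nd ed., Cambridge University Press, 1997.

\bibitem[NZ]{nz} A. Naor and A. Zvavitch, Isomorphic embedding of $\ell_p^n$, $1<p<2$, into $\ell_1^{(1+\e)n}$, Israel J. Math. 122 (2001), 371--380.

\bibitem[Pi]{pi} G. Pisier, On the dimension of the $\ell_p^n$-subspaces of Banach spaces, for $1\le p<2$, Trans. Amer. Math. Soc. 276 (1983), 201--211.

\bibitem[PS]{ps} J. Prochno and C. Sch\"utt, Combinatorial inequalities and subspaces of $L_1$, Studia Math. 211 (2012); arXiv:1204.6025.

\bibitem[Sc]{sc} G. Schechtman, Matrix subspaces of $L_1$, Studia Math. 215 (2013); arXiv:1303.4590.

\end{thebibliography}

\end{document}
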